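\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\m}{\mathfrak m}
\newcommand{\ve}{\varepsilon}
\newcommand{\RCD}{\operatorname{RCD}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\av}{\operatorname*{avg}}

\begin{document}

\title[Rectifiability of harmonic measure in RCD spaces]{Absolutely continuous harmonic measure is rectifiable in spaces with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the one-phase problem for harmonic measure in $\RCD(K,N)$ spaces, a class which contains Alexandrov spaces and Ricci limit spaces, collapsed or not. If the harmonic measure of a bounded domain is absolutely continuous with respect to the co-dimension one Hausdorff measure on a set where the latter is finite, then it is rectifiable on that set. No regularity of the domain is assumed. The proof uses no singular integrals. Their role is taken by a family of vector fields whose divergences are measures by virtue of the Bochner inequality.
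\end{abstract}

\maketitle

\section{Introduction and notation}

Throughout, $(X,d,\m)$ is an $\RCD(K,N)$ space with $K\in\R$ and $1\le N<\infty$. We assume that $\m$ has full support and that $X$ is not a point, and we write $n$ for the essential dimension of $X$ \cite{BS}. Put
$$h(x,r)=\frac{\m(B(x,r))}{r}.$$
The co-dimension one Hausdorff measure $\HH^h$ is obtained from Carath\'eodory's construction by giving each ball $B(x,r)$ the weight $h(x,r)$.

Let $\Omega\subset X$ be a bounded connected open set whose complement has positive capacity. For a Lipschitz function $\varphi$, let $H\varphi$ be the harmonic function in $\Omega$ with $H\varphi-\varphi\in W^{1,2}_0(\Omega)$. The harmonic measure with pole $p\in\Omega$ is the measure on $\partial\Omega$ given by $H\varphi(p)=\int\varphi\,d\omega^p$.

Let $\nu$ be a Radon measure. A compact set $A$ will be called a \emph{piece} for $\nu$ in either of the following two cases.
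\begin{itemize}
\item[(I)] $A$ lies in the reduced boundary of a set of finite perimeter, $A$ is bi-Lipschitz equivalent to a subset of $\R^{n-1}$, and $\nu|_A\ll\HH^{n-1}$.
\item[(II)] For some integer $0\le k\le N-1$, $A$ is bi-Lipschitz equivalent to a subset of $\R^k$, and $\nu$ is $k$-flat at $\nu$-a.e.\ $x\in A$. This means that every limit of $(X,d/r,x,\nu/h(x,r))$ as $r\to0$ is a product $\R^k\times Y'$ carrying the measure $c\,\HH^k|_{\R^k\times\{o'\}}$, with $0<c<\infty$.
\end{itemize}
We say that $\nu|_E$ is \emph{rectifiable} if countably many pieces cover $\nu$-almost all of $E$. Type (II) is needed because $X$ may itself have a boundary: think of a closed ball $X$ and its interior $\Omega$.

Our main result reads as follows.

\begin{theorem}\label{main}
Let $\omega=\omega^p$ be the harmonic measure of $\Omega$. Let $E\subset\partial\Omega$ be a Borel set with $\HH^h(E)<\infty$ and $\omega|_E\ll\HH^h|_E$. Then $\omega|_E$ is rectifiable.
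\end{theorem}

When $\m=\HH^N$ the space is called non-collapsed. Alexandrov spaces with curvature bounded below are of this kind \cite{Pe,ZZ}. Here the statement takes the Euclidean form.

\begin{corollary}\label{cor}
Suppose that $\m=\HH^N$, $\HH^{N-1}(E)<\infty$ and $\omega|_E\ll\HH^{N-1}|_E$. Then $\omega$-almost all of $E$ is covered by countably many bi-Lipschitz images of subsets of $\R^{N-1}$.
\end{corollary}

In Euclidean space this is the theorem of Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa and Volberg \cite{AHM1,AHM2}, a converse to the local F.~and M.~Riesz theorem of Bishop and Jones \cite{BJ}. The finiteness of $\HH^h(E)$ cannot be dropped, because of Wolff's snowflakes \cite{W}. The proof in \cite{AHM2} bounds the Riesz transform of $\omega$ and then appeals to the theorem of Nazarov, Tolsa and Volberg \cite{NTV}. Prat, Puliatti and Tolsa \cite{PPT} carried out that scheme for operators with H\"older coefficients, which covers smooth manifolds. See \cite{T} for a recent survey. Minimizers of the one-phase Bernoulli functional in $\RCD$ spaces were studied by Chan, Zhang and Zhu \cite{CZZ}.

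The scheme of \cite{AHM2,PPT} needs coordinates in which the gradient of the fundamental solution is a Calder\'on--Zygmund kernel. No such coordinates are available here. A Ricci limit space may have no manifold points at all \cite{HNW}, and its Hausdorff dimension need not be an integer \cite{PW}. We argue instead with subharmonic functions, and prove a more general statement.

A function $u\in W^{1,2}_{\rm loc}(U)$ is subharmonic, with Riesz measure $\nu\ge0$, if
\begin{equation}\label{riesz}
\int\varphi\,d\nu=-\int\nabla u\cdot\nabla\varphi\,d\m
\end{equation}
for all Lipschitz $\varphi$ with compact support in $U$. We always take the representative $u(x)=\lim_{r\to0}\operatorname{ess\,sup}_{B(x,r)}u$, and we set
$$S(x,r)=\frac1r\sup_{B(x,r)}u,\qquad \Theta(x,r)=\frac{\nu(B(x,r))}{h(x,r)}.$$

\begin{theorem}\label{sub}
Let $u\ge0$ be subharmonic in an open set $U\subset X$, and let
$$Z=\Big\{x\in U:\ 0<\limsup_{r\to0}S(x,r)<\infty\Big\}.$$
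Then $\nu|_Z$ and $\HH^h|_Z$ have the same null sets, and $\nu|_Z$ is rectifiable.
\end{theorem}

The proof starts from an estimate of $\int u\,|\Hess u|^2$. Such estimates were used to obtain flatness of Ahlfors regular boundaries by Lewis and Vogel \cite{LV} and by Hofmann, Le, Martell and Nystr\"om \cite{HLMN}; see also \cite{HMU}. Without regularity, the difficulty is that the slope of $u$ could fade away and come back infinitely often as the scale shrinks. We exclude this by showing that the flux of $|\nabla u|^{2m}\nabla u$, suitably regularized, is a measure for every $m$. The densities of these measures at a point are the moments of the distribution of slopes in any blow-up, so the slopes do not depend on the blow-up. After that we construct a set of finite perimeter or a harmonic chart. Our use of harmonic charts follows Bru\`e, Pasqualetto and Semola \cite{BPS1}.

One point is left open. In a collapsed space we do not prove that $k=n-1$, or that $\nu\ll\HH^k$, on pieces of type (II). In a non-collapsed space both hold.

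We close this section with the known facts that will be used. They are stated for small balls, with constants depending on $K$ and $N$. In an unbounded $\RCD(0,N)$ space they hold for all balls. Integrals with no measure indicated are taken against $\m$, and $\av$ denotes the average.

\smallskip
\noindent(T1) $X$ is proper, geodesic and locally doubling, and it supports a $(1,1)$-Poincar\'e inequality with dilation $2$ \cite{R}. A function with $|\nabla f|\le L$ a.e.\ in an open set is locally $L$-Lipschitz there. The potential theory of \cite{BB} applies, in particular the comparison principle and the inequalities of Harnack and Caccioppoli. Subharmonic functions are quasicontinuous, and Sobolev functions have Lebesgue points outside a set of capacity zero. The measure $\nu$ vanishes on such sets, and \eqref{riesz} extends to the precise representatives of bounded, compactly supported $\varphi\in W^{1,2}$.

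\smallskip
\noindent(T2) If $H$ is harmonic in $B=B(x,r)$, then $|H|+r|\nabla H|\le C\av_B|H|$ on $\frac12B$. If $H\ge0$, the right side may be replaced by $CH(x)$ \cite{J}. There is a cut-off $0\le\chi\le1$, equal to $1$ on $B$ and supported in $2B$, with $r|\nabla\chi|+r^2|\Delta\chi|\le C$ \cite{MN}.

\smallskip
\noindent(T3) (Bochner's inequality \cite{Sa,G2}.) Let $v$ be locally Lipschitz with locally bounded Laplacian in an open set, and put $q=|\nabla v|^2$. Then $q\in W^{1,2}_{\rm loc}$, $|\nabla q|\le2|\nabla v||\Hess v|$, and
$$2\int\varphi|\Hess v|^2\le\int(2\Delta v\,\nabla v-\nabla q)\cdot\nabla\varphi+2\int\varphi\big((\Delta v)^2-Kq\big)$$
for all bounded, compactly supported $0\le\varphi\in W^{1,2}$. (One reduces to test functions by a cut-off and the heat flow.)

\smallskip
\noindent(T4) Normalized pointed rescalings of $X$ at scales $r_j\to0$ subconverge, inside a common proper metric space, to an unbounded $\RCD(0,N)$ space $(Y,\m_Y)$ \cite{GMS}. Let $f_j\to f$ and $g_j\to g$ be equi-Lipschitz on a ball, with $\Delta f_j\to0$ uniformly. Then $f$ is harmonic, and $\nabla f_j\cdot\nabla g_j\,\m_j\to\nabla f\cdot\nabla g\,\m_Y$ weakly inside the ball \cite{AH}.

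\smallskip
\noindent(T5) An $\RCD(0,N)$ space $Y$ containing a line splits off a factor $\R$ \cite{G1}. If $\phi:Y\to\R^k$ is harmonic and $\nabla\phi_a\cdot\nabla\phi_b=\delta_{ab}$, then $k\le N$, $Y=\R^k\times Y'$, and $\phi$ is the projection \cite{ABS}. If $w$ is harmonic in an open set $W\subset Y$ and $|\nabla w|$ is constant, then $w$ is affine along every geodesic contained in $W$, by the local splitting theorem of \cite{BNS}.

\smallskip
\noindent(T6) Let $\eta>0$. If $r$ is small and the normalized rescaling $(X,d/r,x)$ is close enough to an $\RCD(0,N)$ product $\R^k\times Y'$, then there is a harmonic map $\phi:B(x,4r)\to\R^k$ with $|\nabla\phi|\le C$ and
$$\av_{B(x,4r)}\big(|\nabla\phi_a\cdot\nabla\phi_b-\delta_{ab}|+r^2|\Hess\phi_a|^2\big)\le\eta\quad\text{for all }a,b;$$
see \cite{BPS1}.

\smallskip
\noindent(T7) If $G$ has finite perimeter, then $\Per(G,\cdot)$ is carried by countably many subsets of its reduced boundary, each bi-Lipschitz equivalent to a subset of $\R^{n-1}$ \cite{BPS1,BPS2}. On these sets it has the same null sets as $\HH^h$ \cite{A}, and it is absolutely continuous with respect to $\HH^{n-1}$ \cite{ABP}.

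\smallskip
\noindent(T8) Let $\lambda$ be a Radon measure, $A$ a bounded Borel set, $t>0$, and $D(x)=\limsup_{r\to0}\lambda(B(x,r))/h(x,r)$. If $D\ge t$ on $A$, then $t\HH^h(A)\le C\lambda(A)$. If $D\le t$ on $A$, then $\lambda(A)\le Ct\HH^h(A)$. These are the usual density estimates.

\section{Whitney balls, harmonic liftings}

Until Section \ref{last}, $u$ and $\nu$ are as in Theorem \ref{sub}. For a ball $B$, the \emph{lifting} $H_B$ is the harmonic function in $B$ with $H_B-u\in W^{1,2}_0(B)$. By comparison, $u\le H_B\le\sup_Bu$.

\begin{lemma}\label{basic}
Let $B=B(x,r)$ be a small ball with $2B\Subset U$. Then
\begin{gather}
\Theta(x,r)+\Big(\av_B|\nabla u|^2\Big)^{1/2}\le CS(x,2r),\label{b1}\\
\av_B(H_B-u)\le Cr\,\Theta(x,r).\label{b2}
\end{gather}
If moreover $u(x)=0$, then
\begin{equation}\label{b3}
S(x,r/2)\le C\sum_{j\ge0}2^{-j}\Theta(x,2^{-j}r).
\end{equation}
\end{lemma}

\begin{proof}
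The first estimate follows from Caccioppoli's inequality and \eqref{riesz}.

For the second, let $\tau\in W^{1,2}_0(B)$ solve $-\Delta\tau=1$. Moser iteration gives $0\le\tau\le Cr^2$. Approximating $\tau$ by compactly supported Lipschitz functions with the same bounds, we get
$$\int_B(H_B-u)=\int_B\nabla\tau\cdot\nabla(H_B-u)=-\int_B\nabla\tau\cdot\nabla u\le Cr^2\nu(B).$$

For the third, let $H_j$ be the lifting in $2^{-j}B$. In $2^{-j-1}B$ the function $H_j-H_{j+1}$ is harmonic and lies between $0$ and $H_j-u$. Hence $H_j(x)-H_{j+1}(x)\le C2^{-j}r\,\Theta(x,2^{-j}r)$. Since $H_j(x)\to0$, summation bounds $H_0(x)$. Finally $u\le H_0\le CH_0(x)$ on $\frac12B$.
\end{proof}

By \eqref{b1} and \eqref{b3},
\begin{equation}\label{Z}
Z=\Big\{x:\ u(x)=0,\ \ 0<\limsup_{r\to0}\Theta(x,r)<\infty\Big\}.
\end{equation}
So (T8) shows that $\HH^h|_Z$ is $\sigma$-finite and has the same null sets as $\nu|_Z$.

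Every Borel subset of $Z$ of positive measure contains a compact set $F$ with $\nu(F)>0$ and $\HH^h(F)<\infty$ on which $S(\cdot,r)$ is bounded uniformly for small $r$. Multiplying $u$ by a constant, we may assume that
$$u\le\delta:=\dist(\cdot,F)\quad\text{near }F.$$
By exhaustion, Theorem \ref{sub} is reduced to the next statement, whose proof occupies us until the end of Section \ref{sep}.

\begin{proposition}\label{prop}
Such a set $F$ contains a piece of positive $\nu$-measure.
\end{proposition}

Note that $\m(F)=0$. Also, for any compact set $A\subset U$, with $\delta_A=\dist(\cdot,A)$, Fubini's theorem and doubling give
\begin{equation}\label{fub}
\int_{B(x,r)\setminus A}\Theta\big(y,\tfrac14\delta_A(y)\big)\frac{d\m(y)}{\delta_A(y)}\le C\nu(B(x,2r)\setminus A)
\end{equation}
for $x\in A$ and small $r$.

The gradient of $u$ may be unbounded away from $F$, so we regularize $u$ there.

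\begin{lemma}\label{whit}
In a neighborhood $U_1$ of $F$ there is a locally $L$-Lipschitz function $v$, with $L=L(K,N)\ge1$, such that $u\le v\le L\delta$ and
\begin{equation}\label{lap}
|\Delta v(y)|\le C\,\frac{\Theta(y,\delta(y)/4)}{\delta(y)}\le\frac{C}{\delta(y)}\quad\text{a.e.\ in }U_1\setminus F.
\end{equation}
\end{lemma}

\begin{proof}
Cover the complement of $F$, near $F$, by balls $B_j=B(y_j,\delta(y_j)/100)$ such that the balls $10B_j$ have bounded overlap. By (T2) there is a partition of unity $\chi_j$, supported in $2B_j$, with $\delta|\nabla\chi_j|+\delta^2|\Delta\chi_j|\le C$. Let $H_j$ be the lifting in $10B_j$. Put $v=\sum\chi_jH_j$ off $F$, and $v=0$ on $F$. Then $u\le v\le C\delta$, and $|\nabla v|\le C$ off $F$. Following geodesics, we see that $v$ is locally Lipschitz across $F$ too.

Suppose $y\in2B_i\cap2B_j$. Both $10B_i$ and $10B_j$ contain $B(y,\delta(y)/20)$ and are contained in $B(y,\delta(y)/4)$. So \eqref{b2} and (T2) give
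$$|H_j-H_i|+\delta|\nabla(H_j-H_i)|\le C\delta(y)\,\Theta(y,\delta(y)/4)\quad\text{near }y.$$
Since $\Delta v=\sum_j\big[(H_j-H_i)\Delta\chi_j+2\nabla\chi_j\cdot\nabla(H_j-H_i)\big]$ in $2B_i$, the first inequality in \eqref{lap} follows. The second comes from \eqref{b1}.
\end{proof}

From now on $\Delta v$ and $\Hess v$ refer to $U_1\setminus F$ only. By \eqref{lap} and \eqref{fub},
\begin{equation}\label{lap2}
v|\Delta v|\le C,\qquad \int_{B(x,r)}|\Delta v|\le C\nu(B(x,2r)\setminus F)\quad(x\in F,\ r\text{ small}).
\end{equation}
In particular $\Delta v\in L^1_{\rm loc}(U_1)$.

\section{The estimate of the fluxes. Good points}

Put $q=|\nabla v|^2$ and $Q=2\Delta v\,\nabla v-\nabla q$. Define the vector fields
$$V_0=\nabla v,\qquad V_m=q^m\nabla v+m\,v\,q^{m-1}Q\quad(m\ge1).$$
Apply (T3) to the square of a cut-off for a Whitney ball. This gives $\av_{B_j}\delta^2|\Hess v|^2\le C$, and therefore $V_m\in L^2_{\rm loc}(U_1)$. For Lipschitz $\chi$ with compact support in $U_1$, set
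$$T_m(\chi)=-\int V_m\cdot\nabla\chi .$$

\begin{lemma}\label{flux}
Each $T_m$ is a signed Radon measure in $U_1$. Moreover $v|\Hess v|^2\in L^1_{\rm loc}(U_1)$.
\end{lemma}

\begin{proof}
Let $\chi\ge0$ and $t>0$. Let $\eta$ vanish on $[0,t]$, equal $1$ on $[2t,\infty)$, and be linear in between. Then $\chi\eta(v)$ is supported off $F$, so
\begin{equation}\label{level}
0\le\int\chi\,\eta'(v)\,q=-\int\eta(v)\big(\nabla v\cdot\nabla\chi+\chi\Delta v\big).
\end{equation}
Letting $t\to0$ gives $T_0(\chi)\ge-\int\chi|\Delta v|$. By the Riesz representation theorem, $T_0$ is a signed measure.

Now let $m\ge1$, and let $\psi\ge0$ be Lipschitz with compact support in $U_1\setminus F$. We use (T3) with $\varphi=m\psi vq^{m-1}$. We have
$$Q\cdot\nabla\varphi=mvq^{m-1}Q\cdot\nabla\psi+\psi\big(2mq^m\Delta v-\nabla (q^m)\cdot\nabla v\big)+m(m-1)\psi vq^{m-2}Q\cdot\nabla q,$$
the last term being absent if $m=1$. The middle term integrates to
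$$\int q^m\nabla v\cdot\nabla\psi+(2m+1)\int\psi q^m\Delta v.$$
In the last term, $Q\cdot\nabla q\le q(\Delta v)^2$. As $q$ and $v|\Delta v|$ are bounded, we obtain
$$2m\int\psi vq^{m-1}|\Hess v|^2\le\int V_m\cdot\nabla\psi+C_m\int\psi(|\Delta v|+1).$$

Take $\psi=\chi\eta(v)^2$. We have $|V_m\cdot\nabla v|\le C_mq+2mvq^m|\Hess v|$ and $v\eta'(v)\le2$. Hence
$$2\eta\eta'\,|V_m\cdot\nabla v|\le m\eta^2vq^{m-1}|\Hess v|^2+C_m\eta'q.$$
Absorb the first term on the right, and use \eqref{level} for the second. Then let $t\to0$, recalling that $V_m=0$ a.e.\ on $\{v=0\}$. The result is
$$T_m(\chi)+m\int\chi vq^{m-1}|\Hess v|^2\le C_mT_0(\chi)+C_m'\int\chi(|\Delta v|+1).$$
So $T_m$ is bounded above by a signed Radon measure, and is therefore one itself. The case $m=1$ gives the integrability.
\end{proof}

Let $\sigma=v|\Hess v|^2\,\m+\nu|_{X\setminus F}$. This is a Radon measure in $U_1$ with $\sigma(F)=0$. Let $f_m$ be the density, with respect to $\nu|_F$, of the absolutely continuous part of $T_m$.

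\begin{lemma}\label{good}
For $\nu$-a.e.\ $x\in F$ and every $m\ge0$,
\begin{equation}\label{small}
\sigma(B(x,r))+|T_m-f_m(x)\nu|(B(x,r))=o(h(x,r))\quad\text{as }r\to0.
\end{equation}
\end{lemma}

\begin{proof}
By (T8), if a Radon measure $\lambda$ vanishes on a Borel set $A\subset F$, then $\lambda(B(x,r))=o(h(x,r))$ at $\HH^h$-a.e., hence $\nu$-a.e., point of $A$. This settles $\sigma$.

Given $\ve>0$, discard a $\nu$-null subset of $F$ carrying the singular part of $T_m|_F$. Split the rest into countably many Borel sets $A$ on which $f_m$ oscillates by at most $\ve$. Apply the same remark to $\lambda=(|T_m|+\nu)|_{X\setminus A}$. Since $\Theta(x,r)\le C$ on $F$, the upper density of $|T_m-f_m(x)\nu|$ at $x$ is at most $C\ve$, for a.e.\ $x\in A$.
\end{proof}

By the theorems of Egorov and Lusin, there is a compact set $F_1\subset F$ with $\nu(F_1)>0$ such that, for each $m$, the function $f_m$ is continuous on $F_1$ and \eqref{small} holds uniformly on $F_1$. These are our good points.

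\section{Blow-ups and their slopes}

Let $x_j\in F_1$, $x_j\to x$ and $r_j\to0$. Consider the pointed spaces $(X,d/r_j,x_j)$ with
$$\m_j=\frac{\m}{\m(B(x_j,r_j))},\qquad v_j=\frac v{r_j},\qquad \nu_j=\frac{\nu}{h(x_j,r_j)}.$$
Along a subsequence they converge to an $\RCD(0,N)$ space $(Y,o)$, an $L$-Lipschitz function $w\ge0$ with $w(o)=0$, and a Radon measure $\nu_\infty$. We call this limit a \emph{blow-up over} $x$. If $x_j=x$ for all $j$, we call it a \emph{blow-up at} $x$. The measures $\sigma$ and $T_m$ rescale in the same way as $\nu$.

\begin{lemma}\label{blow}
The set $\{w>0\}$ has finitely many components. In each component $W$, the function $w$ is harmonic and $|\nabla w|$ equals a constant $a_W>0$, its slope. The function $w_W=w\mathbf 1_W$ is subharmonic in $Y$. If $\nu_W$ is its Riesz measure, then, with $c=c(N)>0$:
\begin{itemize}
\item[(a)] $w$ is affine along geodesics contained in $W$. A geodesic with both ends in $\{w=0\}$ stays in $\{w=0\}$.
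\item[(b)] For $y\in\overline W$ and $\rho>0$,
$$\max_{\overline B(y,\rho)}w_W\ge w(y)+ca_W\rho,\qquad ca_W\dist(y,\partial W)\le w(y).$$
\item[(c)] $\nu_W(B(z,\rho))\ge ca_W\,h(z,\rho)$ for $z\in\partial W$ and $\rho>0$.
\item[(d)] $\sum_Wa_W^{2m}\nu_W=f_m(x)\,\nu_\infty$ for every $m\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
Near a compact subset of $\{w>0\}$, the functions $v_j$ and the rescaled distances to $F$ are bounded below. So, by \eqref{lap} and \eqref{small}, $\Delta v_j\to0$ uniformly there and $\int|\nabla q_j|^2d\m_j\to0$. By (T4) and the Poincar\'e inequality, $w$ is harmonic, $|\nabla w|$ is a constant $a_W$ in $W$, and $q_j\to a_W^2$ locally in $L^1$. Since $W\ne Y$ and $w=0$ on $\partial W$, we have $a_W>0$. The function $w_W$ is $a_W$-Lipschitz. It is subharmonic by the computation \eqref{level}.

The first part of (a) is (T5). The second part follows, because an affine function on an interval cannot be positive inside and vanish at both ends.

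If $B=B(y,\rho)\subset W$, apply (T2) to the nonnegative harmonic functions $w$ and $\sup_Bw-w$. This gives the second inequality in (b), and the first one for small $\rho$. Now let $y\in W$ and let $M(\rho)$ be the maximum in (b). Applying the local inequality at a maximum point, we get $M(\rho+s)\ge M(\rho)+ca_Ws$ for small $s>0$. As $M$ is continuous, (b) holds for all $\rho$. It extends to $\overline W$ by continuity.

By (b) and the Lipschitz bound, for all large $\rho$ each component contains a ball of radius $c\rho$ inside $B(o,3\rho)$. Doubling then bounds the number of components.

For $z\in\partial W$, the function $w_W$ satisfies $ca_W\le S(z,\rho)\le a_W$ at all scales. By \eqref{b1} and \eqref{b3}, we have $\Theta(z,2^{-i}\rho)\ge c'a_W$ for some $0\le i\le C$. Doubling gives (c).

It remains to prove (d). Let $\chi$ be a Lipschitz function with bounded support in the ambient space of (T4), and let $V_{m,j}$ be the rescaled fields. By \eqref{small} and the continuity of $f_m$,
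$$-\int V_{m,j}\cdot\nabla\chi\,d\m_j\longrightarrow f_m(x)\int\chi\,d\nu_\infty.$$
By \eqref{lap2}, \eqref{small} and Cauchy--Schwarz, the integral of $|V_{m,j}-q_j^m\nabla v_j|$ over any bounded set tends to $0$. Next, sum the rescaled identity \eqref{level} over the levels $2^{-i}t$, $i\ge0$. This shows that
$$\int_{B(x_j,R)\cap\{v_j\le2t\}}q_j\,d\m_j\le C(R)\,t\quad\text{for large }j.$$
Thus the set $\{v_j\le2t\}$ contributes $O(t^{1/2})$ to $\int q_j^m\nabla v_j\cdot\nabla\chi\,d\m_j$. On the remaining part we can pass to the limit, using (T4) and $q_j\to a_W^2$. Letting $t\to0$, we find that the limit above equals
$$-\sum_Wa_W^{2m}\int_W\nabla w\cdot\nabla\chi\,d\m_Y=\sum_Wa_W^{2m}\int\chi\,d\nu_W.\qedhere$$
\end{proof}

We can now show that the slopes do not fade. This is the key step.

\begin{theorem}\label{key}
There are a compact set $F_0\subset F_1$ with $\nu(F_0)>0$ and a constant $0<b\le1$ with the following properties. For every blow-up over a point of $F_0$, every component $W$, and all $y\in\overline W$, $z\in\partial W$ and $\rho>0$,
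\begin{gather}
\max_{\overline B(y,\rho)}w_W\ge w(y)+b\rho,\qquad b\dist(y,\partial W)\le w(y),\label{grow}\\
\nu_\infty(B(z,\rho))\ge b\,h(z,\rho).\label{low}
\end{gather}
Moreover, $w\not\equiv0$ in every blow-up at a point of $F_0$.
\end{theorem}

\begin{proof}
Take a blow-up over $x\in F_1$ with $w\not\equiv0$. Choose a ball $B\subset Y$ so large that $p_W:=\nu_W(B)>0$ for all $W$. By Lemma \ref{blow}(d), we have $f_0(x)>0$ and
$$\frac{\sum_Wp_W\,a_W^{2m}}{\sum_Wp_W}=\frac{f_m(x)}{f_0(x)}\qquad\text{for all }m\ge0.$$
The left sides are the moments of a probability measure $\pi_x$ on $[0,L^2]$ whose support is the finite set $\{a_W^2\}$. Moments determine such a measure. Hence \emph{all nonzero blow-ups over $x$ have the same set of slopes}.

Every $x\in F_1$ has a nonzero blow-up, since $x\in Z$ and $v\ge u$. So the least slope $a(x)>0$ is well defined. It is a Borel function, because $x\mapsto\pi_x$ is weakly continuous. Choose a compact set $F_0$ of positive measure on which $a$ is bounded below. As $f_0$ is bounded on $F_1$, Lemma \ref{blow} yields \eqref{grow} and \eqref{low}.

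Finally, let $x\in F_0$ and $s(r)=r^{-1}\sup_{B(x,r)}v$. This is a continuous function of $r$. Suppose that $s(\rho_j)\to0$ for some $\rho_j\to0$. Fix
$$0<\ve<\min\Big(b,\ \limsup_{r\to0}s(r)\Big),$$
and let $r_j$ be the largest $r<\rho_j$ with $s(r)=\ve$. Then $\rho_j/r_j\ge\ve/s(\rho_j)\to\infty$. The blow-up at the scales $r_j$ is therefore nonzero, and satisfies $\sup_{B(o,R)}w\le\ve R$ for all $R\ge1$. This contradicts \eqref{grow}.
\end{proof}

\section{Separating and non-separating blow-ups}\label{sep}

By (T8), $\nu$-a.e.\ $x\in F_0$ is a \emph{density point}, in the sense that
\begin{equation}\label{dens}
\nu(B(x,r)\setminus F_0)=o(h(x,r)).
\end{equation}
Call a blow-up \emph{separating} if $\overline W\ne Y$ for some component $W$ of $\{w>0\}$. Proposition \ref{prop} follows from Lemmas \ref{caseI} and \ref{caseII} below.

Write $\delta_0=\dist(\cdot,F_0)$, fix $\ve=b/20$, and put
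$$P=\{v>\ve\delta_0\},\qquad P'=\{\ve\delta_0<v\le2\ve\delta_0\}.$$
We first show that the transition region $P'$ lies close to mass of $\nu$ outside $F_0$.

\begin{lemma}\label{trans}
There is $c_1>0$ such that $\Theta(y,\delta_0(y)/4)\ge c_1$ for all $y\in P'$ close enough to $F_0$.
\end{lemma}

\begin{proof}
Otherwise there are $y_j\in P'$ with $r_j=\delta_0(y_j)\to0$ and $\Theta(y_j,r_j/4)\to0$. Blow up at the scales $r_j$ around points of $F_0$ nearest to $y_j$. The limit $y$ of $y_j$ satisfies $0<w(y)\le b/10$ and $\nu_\infty(B(y,1/4))=0$. By \eqref{grow}, the boundary of its component has a point within $1/10$ of $y$. This contradicts \eqref{low}.
\end{proof}

Next we show that paths in $P$ can be raised to a prescribed level of $v$. Thus different components of a blow-up cannot be joined in $P$ by passing through smaller scales.

\begin{lemma}\label{push}
There is a constant $A_0$ such that the following holds for small $\tau>0$. Let $\gamma$ be a path in $P$, lying in a fixed small neighborhood of $F_0$, from $y_1$ to $y$. Suppose $v(y_1)>2\tau$. Then there is a path from $y_1$ to a point of $\overline B(y,A_0\tau)$ which stays within $A_0\tau$ of $\gamma$ and on which $v\ge\tau$.
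\end{lemma}

\begin{proof}
Set
$$\kappa=\frac1{20L},\qquad\theta=\frac{b\kappa}4,\qquad A_0=\frac{4\kappa}\theta,\qquad A_1=A_0+\frac{2+LA_0}\ve.$$
We claim that if $t$ is small, $t\le v(z)\le2t$ and $\delta_0(z)\le A_1t$, then:
\begin{itemize}
\item[(i)] $\max_{\overline B(z,\kappa t)}v\ge v(z)+2\theta t$;
\item[(ii)] on any geodesic with ends $z',z''\in\overline B(z,2\kappa t)$, we have $v\ge\min(v(z'),v(z''))-\theta t$.
\end{itemize}
If the claim fails for some $t_j\to0$ and $z_j$, blow up at the scales $t_j$ around points of $F_0$ nearest to $z_j$. In the limit $w(z)\ge1$, so $\overline B(z,4\kappa)$ lies in a single component. Then the failure of (i) contradicts \eqref{grow}, and the failure of (ii) contradicts Lemma \ref{blow}(a).

On $\gamma$ we have $v\ge\tau(1+\theta)^{-i}$ for some integer $i\ge0$. We raise the path in $i$ steps. A step starts from a path on which $v\ge t$ and produces one on which $v\ge(1+\theta)t$. The new path lies within $4\kappa t$ of the old one, and its terminal point moves by at most $\kappa t$.

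The displacement accumulated before the step at level $t$ is at most $4\kappa t/\theta=A_0t$. So a point $z$ of the current path with $v(z)\le2t$ is within $A_0t$ of a point $z^*\in\gamma$ with $v(z^*)\le(2+LA_0)t$. As $z^*\in P$, we get $\delta_0(z)\le A_1t$. Hence the claim applies to $z$.

To perform the step, divide the path into arcs of diameter at most $\kappa t$. Call a vertex $z$ \emph{low} if $v(z)\le2t$, and move each low vertex to a maximum point of $v$ in $\overline B(z,\kappa t)$. By (i), all vertices now have $v\ge(1+2\theta)t$. Keep the arcs that had no low end: on them $v\ge2t-L\kappa t\ge(1+\theta)t$. Replace every other arc by a geodesic between its new ends. On it $v\ge(1+\theta)t$, by (ii). The point $y_1$ is never low, so it does not move.
\end{proof}

\begin{lemma}\label{caseI}
If there is a separating blow-up at some density point $x\in F_0$, then $F_0$ contains a piece of type {\rm(I)} of positive measure.
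\end{lemma}

\begin{proof}
Let $r_j$ be the scales of the blow-up, and let $y_2\notin\overline W$. By \eqref{grow}, there is $y_1\in W$ with $w(y_1)>2\ve\,d(y_1,o)$. Fix $R$ such that $y_1,y_2\in B(o,R/4)$. Let $y_{1,j},y_{2,j}\in X$ converge to these points, and put $D_j=B(x,Rr_j)$. Below, $c>0$ may depend on the blow-up but not on $j$, and $j$ is large.

Since $\delta_0\le d(\cdot,x)$, we have $v>2\ve\delta_0$ on $B(y_{1,j},cr_j)$. Let $P_j$ be the connected component of $P\cap D_j$ which contains this ball. It is open and path connected.

We claim that every limit $y$ of points of $P_j$ lies in $\overline W$. Apply Lemma \ref{push} with $\tau=\tau'r_j$, where $0<2\tau'<w(y_1)$, and take a Hausdorff limit of the resulting paths. We obtain a compact connected set on which $w\ge\tau'$, which contains $y_1$ and comes within $A_0\tau'$ of $y$. This set lies in $W$. Letting $\tau'\to0$ proves the claim. Consequently $P_j$ does not meet $B(y_{2,j},cr_j)$.

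Define
$$g=\mathbf 1_{P_j}\min\Big(1,\ \frac v{\ve\delta_0}-1\Big)\quad\text{in }D_j\setminus F_0.$$
This function is locally Lipschitz there, and $|\nabla g|\le C\mathbf 1_{P'}/\delta_0$. By Lemma \ref{trans}, \eqref{fub} and \eqref{dens},
\begin{equation}\label{off}
\int_{D_j\setminus F_0}|\nabla g|\le C\nu(2D_j\setminus F_0)=o(h(x,r_j)).
\end{equation}
Since $\HH^h(F_0)<\infty$, there are Lipschitz functions $0\le\zeta_i\le1$, vanishing near $F_0$, with $1-\zeta_i\to0$ in $L^1$ and $\sup_i\int|\nabla\zeta_i|<\infty$. Considering $\zeta_ig$, we see that $g\in BV(D_j)$.

Now $g=1$ on $B(y_{1,j},cr_j)$ and $g=0$ a.e.\ on $B(y_{2,j},cr_j)$. So the Poincar\'e inequality gives $|Dg|(D_j)\ge c\,h(x,r_j)$. Comparing with \eqref{off}, we conclude that $|Dg|(F_0\cap D_j)>0$ for large $j$.

Multiply $g$ by a cut-off and apply the coarea formula. This produces a set $G$ of finite perimeter with $\Per(G,F_0)>0$. Since $\nu$ and $\HH^h$ have the same null sets on $F_0$, the lemma follows from (T7).
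\end{proof}

\begin{lemma}\label{caseII}
If no blow-up at a density point of $F_0$ is separating, then $F_0$ contains a piece of type {\rm(II)} of positive measure. If $\m=\HH^N$, this piece has $k=N-1$.
\end{lemma}

\begin{proof}
For a harmonic map $\phi$ from a ball of $X$ into $\R^k$, the entries of the Gram matrix $\Gamma_\phi=(\nabla\phi_a\cdot\nabla\phi_b)$ are locally bounded $W^{1,2}_{\rm loc}$ functions, by (T2) and (T3). So $\Gamma_\phi$ has a Lebesgue value $\nu$-a.e. Suppose this value is invertible at a point $x$. By (T4) and (T5), every blow-up at $x$ has $Y=\R^k\times Y'$. Moreover, $(\phi-\phi(x))/r_j$ subconverges to an invertible linear function of the first factor. In particular $k\le N$.

Let $k\ge0$ be the largest integer for which some $\Gamma_\phi$ is invertible on a subset of $F_0$ of positive $\nu$-measure. Fix such a $\phi$. Let $F_2$ be the set of density points of $F_0$ at which $\Gamma_\phi$ has an invertible Lebesgue value.

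Consider a blow-up at $x\in F_2$, and write $o=(0,o')$. It is nonzero by Theorem \ref{key}, and it is not separating. So $W=\{w>0\}$ is connected and dense, and $\{w=0\}=\partial W$. By \eqref{low} and (T8), $\partial W$ has locally finite $\HH^h$ measure, whence $\m_Y(\partial W)=0$.

By Bochner's inequality, $w$ and the coordinates of $\R^k$ have vanishing Hessians in $W$. Hence the partial derivatives of $w$ along $\R^k$ are constant a.e.\ in $Y$. Since $w\ge0$, they vanish. Thus $w$ is invariant under the translations of $\R^k$. We claim that
\begin{equation}\label{zero}
\{w=0\}=\R^k\times\{o'\}.
\end{equation}

Suppose not. Then $w$ vanishes at some point $(0,y')\ne o$. Let $z$ be the midpoint of a geodesic from $o$ to $(0,y')$. By Lemma \ref{blow}(a), $z\in\partial W$. The geodesic lies in $\{0\}\times Y'$, so by (T5) every tangent of $Y$ at $z$ splits off $\R^{k+1}$.

Fix $\eta>0$. Take $\rho$ small and then $j$ large, and let $B=B(z_j,\rho r_j)\subset X$, where $z_j\to z$. Write $h(B)=h(z_j,\rho r_j)$. By \eqref{low} and \eqref{dens},
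\begin{equation}\label{mass}
\nu(B\cap F_0)\ge\tfrac b2\,h(B).
\end{equation}
Let $\psi:4B\to\R^{k+1}$ be the harmonic map given by (T6), and put $e=\sum_{a,b}|(\Gamma_\psi)_{ab}-\delta_{ab}|$. Then
$$\av_{4B}\big(e^2+(\rho r_j)^2|\nabla e|^2\big)\le C\eta.$$
As $B$ meets $F$, \eqref{b1} gives $\av_{2B}|\nabla u|^2\le C$. With a cut-off $\chi$ for $B$, we obtain
$$\int_Be\,d\nu\le-\int\nabla u\cdot\nabla(\chi e)\le C\eta^{1/2}h(B).$$
If $\eta$ is small, this and \eqref{mass} show that $e<1$ on a subset of $F_0$ of positive measure. On that subset $\Gamma_\psi$ is invertible. This contradicts the maximality of $k$ and proves \eqref{zero}.

By Lemma \ref{blow}(d), the measure $\nu_\infty=\nu_W/f_0(x)$ is nonzero, translation invariant, and carried by $\R^k\times\{o'\}$. So it is a positive multiple of $\HH^k$ on that plane. In other words, $\nu$ is $k$-flat at $x$. By \eqref{b1} and \eqref{low}, we have $\nu_\infty(B(o,\rho))\approx h(o,\rho)$, and therefore $\m_Y(B(o,\rho))\approx\rho^{k+1}$ for all $\rho>0$. The Bishop--Gromov inequality gives $k+1\le N$. If $\m=\HH^N$, then $\m$ is locally Ahlfors $N$-regular \cite{DG}, so $\m_Y(B(o,\rho))\approx\rho^N$ and $k=N-1$.

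Finally, for each $x\in F_2$ there is an integer $i$ such that
\begin{equation}\label{bil}
|\phi(y)-\phi(x)|\ge d(x,y)/i\quad\text{for all }y\in F_0\cap B(x,1/i).
\end{equation}
Indeed, otherwise there are $y_j\to x$ in $F_0\setminus\{x\}$ with $|\phi(y_j)-\phi(x)|=o(d(x,y_j))$. Blowing up at the scales $d(x,y_j)$, we would find a zero of $w$ in $\{0\}\times Y'$ at distance $1$ from $o$, contrary to \eqref{zero}.

Choose a compact subset of $F_2$, of positive measure and diameter less than $1/i$, on which \eqref{bil} holds with a fixed $i$. The map $\phi$ is bi-Lipschitz on this set, which is the required piece.
\end{proof}

This completes the proof of Proposition \ref{prop}, and with it that of Theorem \ref{sub}.

\section{Harmonic measure: its density and its rectifiability}\label{last}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a ball $B_0\Subset\Omega$. Since $\Omega$ is bounded and its complement has positive capacity, there is $u\in W^{1,2}_0(\Omega)$ with $-\Delta u=\mathbf 1_{B_0}$ in $\Omega$. It is nonnegative, and we extend it by zero. For Lipschitz $\varphi$, the function $H\varphi$ is harmonic in $\Omega$ and $\varphi-H\varphi\in W_0^{1,2}(\Omega)$. Hence
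$$\int\nabla u\cdot\nabla\varphi=\int\nabla u\cdot\nabla(\varphi-H\varphi)=\int_{B_0}(\varphi-H\varphi).$$
So $u$ is subharmonic in $U=X\setminus\overline{B_0}$, with Riesz measure $\nu=\int_{B_0}\omega^y\,d\m(y)$. By Harnack's inequality, $\omega=f\nu$ with $f$ bounded above and away from zero.

We check that $\nu$-a.e.\ $x\in E$ satisfies the three conditions in \eqref{Z}. First, $u$ is quasicontinuous and belongs to $W_0^{1,2}(\Omega)$, so it vanishes on $\partial\Omega$ outside a set of capacity zero. Second, by (T8) the set where $\limsup_{r\to0}\Theta(x,r)=\infty$ is $\HH^h$-null. Its intersection with $E$ is then $\nu$-null, by absolute continuity. Third, since $\HH^h(E)<\infty$, (T8) shows that the subset of $E$ where $\Theta(x,r)\to0$ is $\nu$-null.

Thus $\nu(E\setminus Z)=0$, and $\nu|_E$ is rectifiable by Theorem \ref{sub}. The argument of Lemma \ref{good} gives $|\omega-f(x)\nu|(B(x,r))=o(h(x,r))$ for $\nu$-a.e.\ $x\in Z$. So the pieces for $\nu$ found in $Z$ are also pieces for $\omega$.
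\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $\m=\HH^N$, then $n=N$, and $h(x,r)\approx r^{N-1}$ for $x$ in a bounded set and small $r$ \cite{DG}. Hence $\HH^h$ is comparable to $\HH^{N-1}$ on $\partial\Omega$, and Theorem \ref{main} applies. By Lemmas \ref{caseI} and \ref{caseII}, all the pieces are bi-Lipschitz equivalent to subsets of $\R^{N-1}$.
\end{proof}

\end{document}
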